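# Carleson measures for the model spaces $K^p_\Theta$ and the two-weight Hilbert transform in $L^p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every inner function $\Theta$ and every $1<p<\infty$, we characterize the measures $\mu$ on the closed disc for which $K^p_\Theta$ embeds boundedly, or compactly, into $L^p(\mu)$. This solves Cohn's embedding problem in that range. The same argument proves both conjectures of Hytönen and Vuorinen on the two-weight $L^p$ inequality for the Hilbert transform, for all $1<p<\infty$ and arbitrary measures.

## 1. Introduction

Let $\Theta$ be an inner function and $K^p_\Theta=H^p\cap\Theta\overline{H^p_0}$, where $1<p<\infty$. Functions continuous on $\overline{\mathbb D}$ are dense in $K^p_\Theta$ [1]. For a finite positive measure $\mu$ on $\overline{\mathbb D}$, let $\mathcal J_\mu:K^p_\Theta\to L^p(\mu)$ be the inclusion, defined on these functions. Cohn [6] asked in 1982 when it is bounded.

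### Previous results

Volberg and Treil [22] gave a geometric sufficient condition. Aleksandrov [3] showed that it is necessary exactly when $\Theta$ is one-component, and that otherwise the answer depends on $p$. Baranov [5] found wider sufficient conditions and characterized compactness for one-component functions. Nazarov and Volberg [17] showed that testing on reproducing kernels is insufficient in general.

For $p=2$ and arbitrary $\Theta$, Lacey, Sawyer, Shen, Uriarte-Tuero and Wick [12] characterized boundedness and compactness by testing conditions, using Clark measures. To my knowledge, no characterization for general $\Theta$ was known for any $p\ne2$.

The underlying problem is the two-weight inequality for the Hilbert transform. For $p=2$ it was solved by Lacey, Sawyer, Shen and Uriarte-Tuero [11] and Lacey [10], building on Nazarov, Treil and Volberg [16]. Hytönen [8] allowed common point masses.

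For $p\neq2$, scalar testing is insufficient [4]. Hytönen and Vuorinen [9] conjectured two characterizations by *quadratic* testing, one global and one local. The best previous result for nondoubling measures is due to Sawyer and Wick [19]. It assumes $4/3<p<4$, no common point masses, and additional "extended energy" conditions.

### New results

For a kernel $k$ and measures $\sigma,\omega$, write
$$Tf(x)=\int k(x,t)f(t)\,d\sigma(t),\qquad T^*g(t)=\int\overline{k(x,t)}g(x)\,d\omega(x).$$
Given a family $\mathcal Q$ of sets, let $\mathfrak T_p(T;\mathcal Q)$ be the least $N$ such that
$$
\begin{aligned}
\Big\|\Big(\sum|a_iT1_{Q_i}|^2\Big)^{1/2}\Big\|_{L^p(\omega)}&\le N\Big\|\Big(\sum|a_i|^21_{Q_i}\Big)^{1/2}\Big\|_{L^p(\sigma)},\\
\Big\|\Big(\sum|a_iT^*1_{Q_i}|^2\Big)^{1/2}\Big\|_{L^{p'}(\sigma)}&\le N\Big\|\Big(\sum|a_i|^21_{Q_i}\Big)^{1/2}\Big\|_{L^{p'}(\omega)}
\end{aligned}\tag{1}
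$$
for all finite sequences of sets $Q_i\in\mathcal Q$ and scalars $a_i$. For $p=2$ this is ordinary testing on one set at a time.

Carleson's contour construction [7, Theorem VIII.5.1] gives an absolute constant $\delta>0$ and a smooth function $\chi:\mathbb D\to[0,1]$ such that:

- $\chi=1$ where $|\Theta|\ge1/2$, and $\chi=0$ where $|\Theta|<\delta$;
- $\sigma_\Theta=|\bar\partial\chi|\,dA$ is a Carleson measure with an absolute constant.

Thus $\sigma_\Theta$ is smoothed arclength on a Carleson contour of $\Theta$. It depends on neither $p$ nor $\mu$.

Let $\mathcal S$ consist of $\overline{\mathbb D}$ and the boxes $S(I)=\{r\zeta:\zeta\in I,\ e^{-|I|}<r\le1\}$ over all arcs of length $|I|\le1$. For measures $\sigma$ and $\omega=\mu$ on $\overline{\mathbb D}$, put
$$C_\rho g(z)=\int\frac{g(w)\,d\sigma(w)}{1-\rho\bar wz},\qquad \mathfrak T_p(\sigma,\mu)=\sup_{0<\rho<1}\mathfrak T_p(C_\rho;\mathcal S).$$

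**Theorem A.** *Let $\Theta$ be any inner function and $1<p<\infty$.*

1. *$\|\mathcal J_\mu\|\asymp\mathfrak T_p(\sigma_\Theta,\mu)$, with constants depending only on $p$.*
2. *$\mathcal J_\mu$ is compact if and only if $\mathfrak T_p(1_{\{|w|>r\}}\sigma_\Theta,\mu)\to0$ as $r\to1$.*

A family of operators has *$\ell^2$-bound* $N$ if $\|(\sum|R_if_i|^2)^{1/2}\|\le N\|(\sum|f_i|^2)^{1/2}\|$ for all finite sequences $R_i$ in the family and all $f_i$. For locally finite measures $\sigma,\omega$ on $\mathbb R$, let
$$H_\varepsilon f(x)=\int_{|x-t|>\varepsilon}\frac{f(t)\,d\sigma(t)}{x-t}.$$
Let $\mathcal I$ be the family of intervals $I=[a,b)$, with centers $c_I$. Define:

- $\mathfrak T=\sup_\varepsilon\mathfrak T_p(H_\varepsilon;\mathcal I)$;
- $\mathfrak T^{\rm loc}$ in the same way, with the $i$th term on each left side of (1) multiplied by $1_{Q_i}$;
- $\mathcal A$, the quadratic Muckenhoupt constant, as the sum of the $\ell^2$-bounds of the families
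$$A_If=1_I\int_{\mathbb R\setminus I}\frac{f\,d\sigma}{|t-c_I|},\qquad A'_Ig=1_I\int_{\mathbb R\setminus I}\frac{g\,d\omega}{|x-c_I|},$$
acting $L^p(\sigma)\to L^p(\omega)$ and $L^{p'}(\omega)\to L^{p'}(\sigma)$ respectively.

**Theorem B.** *For $1<p<\infty$ and arbitrary locally finite positive measures $\sigma,\omega$ on $\mathbb R$,*
$$\sup_{\varepsilon>0}\|H_\varepsilon\|_{L^p(\sigma)\to L^p(\omega)}\asymp\mathfrak T\asymp\mathfrak T^{\rm loc}+\mathcal A,$$
*with constants depending only on $p$.*

This proves both conjectures of [9]. It also shows that the weak boundedness hypothesis in the local conjecture is redundant.

### Method

Both theorems follow from a theorem on a finite tree (Section 3). Factorization reduces that theorem to an $L^2$ estimate with auxiliary $A_2$ weights. We use the martingale and stopping-time framework of [16] and the monotonicity idea of [13, 11].

The main new step is Lemma 7, which reduces sums over the tree to sums over paths. It replaces both the functional energy argument of [11] and the recursion for the stopping form in [10]. No random grids are needed, and the known $p=2$ theorems are not used.

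## 2. Tools

We use the following standard results.

**(T1)** A bounded operator $T:L^p\to L^p$ has $\ell^2$-bound $\lesssim\|T\|$ (Marcinkiewicz–Zygmund). Hence $\mathfrak T_p(T;\mathcal Q)\lesssim\|T\|$. Also, $\ell^2$-bounds pass to adjoints.

**(T2)** The conditional expectations of a filtration have $\ell^2$-bound $C_p$ on $L^p$, $1<p<\infty$ (Stein's inequality).

**(T3)** Let $w$ be a weight on a finite filtered measure space, with $\langle w\rangle_Q\langle w^{-1}\rangle_Q\le A$ for all atoms $Q$ of the filtration. Then Doob's maximal operator and all martingale transforms with signs $\pm1$ have norm at most $C(A)$ on $L^2(w)$. No regularity of the filtration is required [20, 21].

**(T4)** For measures $\alpha,\beta$ on the line, Hardy's inequality holds in the form [15, 8]
$$\int\Big|\int_{(-\infty,x]}f\,d\alpha\Big|^2d\beta(x)\lesssim\sup_r\alpha((-\infty,r])\,\beta([r,\infty))\int|f|^2d\alpha .$$

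**(T5)** Let $\mathcal G$ be a finite family of dyadic cubes and $\tau_Q\ge0$. The operator $f\mapsto\sum_{Q\in\mathcal G}\tau_Q1_Q\int_Qf\,d\sigma$ has norm $\lesssim N$ from $L^p(\sigma)$ to $L^p(m)$ if, for all $R\in\mathcal G$,
$$\Big\|\sum_{Q\subset R}\tau_Q\sigma(Q)1_Q\Big\|_{L^p(m)}\le N\sigma(R)^{1/p},\qquad\Big\|\sum_{Q\subset R}\tau_Qm(Q)1_Q\Big\|_{L^{p'}(\sigma)}\le Nm(R)^{1/p'}.$$
See [14].

Weights called $U$ go with $\sigma$, and weights called $u$ go with $\omega$. We write $\|f\|_U^2=\int|f|^2U\,d\sigma$, $U(E)=\int_EU\,d\sigma$ and $U^{-1}(E)=\int_EU^{-1}d\sigma$, and similarly for $u$. The next lemma is the Maurey–Rubio de Francia factorization argument; compare [18].

**Lemma 1.** *Let $p>2$ and $r=(p/2)'$. Let $\mathcal R$ be a family of linear operators $L^p(\sigma)\to L^p(\omega)$ with $\ell^2$-bound $N$. For every $0\le u\in L^r(\omega)$ there is $U\ge0$ with $\|U\|_{L^r(\sigma)}=\|u\|_{L^r(\omega)}$ such that $\|Rf\|_u\le N\|f\|_U$ for all $R\in\mathcal R$.*

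*Proof.* Normalize $N=\|u\|_r=1$. Consider the functions $\sum|f_i|^2$ for which $\sum\|R_if_i\|_u^2\ge1$ for some $R_i\in\mathcal R$. They form a convex set. By Hölder's inequality this set misses the open unit ball of $L^{p/2}(\sigma)$. Hahn–Banach gives $U$ of norm one in $L^r(\sigma)$ whose pairing with each of these functions is at least $1$. Replace $U$ by $|U|$ and use homogeneity. ∎

## 3. The Hilbert transform on a tree

Let $\mathcal D$ consist of the open dyadic subintervals of an interval $I_0$ of generations $0,\dots,n$. Let $X=\{c_I:I\in\mathcal D\}$. As a subset of $X$, an interval $I$ is $\{c_J:J\subset I\}$. Lengths and distances are Euclidean, and $\subset$ allows equality. The parent of $I$ is $\hat I$. Define
$$h(c_J,c_I)=\begin{cases}(c_J-c_I)^{-1},&I\cap J=\emptyset,\\0,&\text{otherwise.}\end{cases}$$
This kernel is antisymmetric and has the following property.

**(P)** If $K\in\mathcal D$ and $t\in X\setminus K$, then either $h(x,t)=0$ for all $x\in K$, or $h(x,t)=1/(x-t)$ for all $x\in K$.

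The first case occurs exactly when $t$ is the center of an ancestor of $K$. In this section $T$ has kernel $h$, and $\sigma,\omega$ are measures on $X$.

**Theorem C.** *For $1<p<\infty$, we have $\|T\|_{L^p(\sigma)\to L^p(\omega)}\le C_p\,\mathfrak T_p(T;\mathcal D)$.*

Adding $\epsilon$ times counting measure to $\sigma$ and $\omega$ increases the testing constant by at most $O(\epsilon^{1/p}+\epsilon^{1/p'})$. We may therefore assume that all points have positive mass. We may also take functions to be real.

A non-minimal interval $I$ splits into three *children*: its two halves and $\{c_I\}$. This defines a filtration on $X$. Write $\langle f\rangle_I$ for averages and $M$ for the maximal operator, so that $Mf\ge|f|$. Put
$$\Delta_If=\sum_{K\text{ child of }I}(\langle f\rangle_K-\langle f\rangle_I)1_K,$$
with $\Delta_I=0$ for minimal $I$. These operations use $\sigma$ on the domain side of $T$ and $\omega$ on the target side.

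**Proposition 2.** *Suppose that for all $I\in\mathcal D$,*
$$U(I)U^{-1}(I)\le A\sigma(I)^2,\qquad u(I)u^{-1}(I)\le A\omega(I)^2,\tag{2}$$
$$\|T1_I\|_u^2\le U(I),\qquad\|T^*1_I\|_{1/U}^2\le u^{-1}(I).\tag{3}$$
*Then $\|Tf\|_u\le C(A)\|f\|_U$.*

### 3.1. Proposition 2 implies Theorem C

Let $N=\mathfrak T_p(T;\mathcal D)$. For $p=2$, use constant weights. By duality it remains to treat $p>2$. Put $r=(p/2)'$.

By (1) and (T2), the families
$$R_If=\langle f\rangle_I\,T1_I,\qquad R'_Ig=\langle g\rangle_I\,T^*1_I$$
have $\ell^2$-bound $\lesssim N$ on $L^p$ and $L^{p'}$ respectively. Thus $\{R_I\}\cup\{(R'_I)^*\}$ has $\ell^2$-bound $\lesssim N$ from $L^p(\sigma)$ to $L^p(\omega)$.

For nonzero $v\ge0$, let $\tilde v=\sum_{k\ge0}(2r')^{-k}M^kv$. By Doob's inequality, $\tilde v\ge v$, $\|\tilde v\|_r\le2\|v\|_r$ and $M\tilde v\le2r'\tilde v$. In particular $\tilde v$ satisfies (2) with $A=2r'$.

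Given $f$, choose $u_0\ge0$ with $\|u_0\|_r=1$ and $\|Tf\|_p=\|Tf\|_{u_0}$. Set $u=\tilde u_0$. Let $U_0$ be given by Lemma 1 for $u$, and set $U=\tilde U_0$. Then $R_I$ and $(R_I')^*$ have norm $\lesssim N$ from $L^2(U\sigma)$ to $L^2(u\omega)$. Hence $R_I'$ has norm $\lesssim N$ from $L^2(\omega/u)$ to $L^2(\sigma/U)$.

Applying $R_I$ and $R'_I$ to $1_I$ gives (3), with $CN^2U$ in place of $U$. Therefore
$$\|Tf\|_p\le\|Tf\|_u\lesssim N\|f\|_U\lesssim N\|f\|_p.\qquad∎$$

### 3.2. Estimates on a chain

For the rest of Section 3, assume (2) and (3). Constants depend only on $A$. The hypotheses are symmetric under
$$(T,\sigma,\omega,U,u)\leftrightarrow(-T^*,\omega,\sigma,1/u,1/U).$$
By (T3), for each of the four weights $w=U^{\pm1},u^{\pm1}$,
$$\sum_{J\subset I}\|\Delta_Jf\|_w^2\asymp\|1_I(f-\langle f\rangle_I)\|_w^2\lesssim\|1_If\|_w^2,\tag{4}$$
$$\Big\|\sum_K\langle|f_K|\rangle_K1_K\Big\|_w\lesssim\Big\|\sum_K|f_K|1_K\Big\|_w.\tag{5}$$
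The equivalence in (4) follows by averaging over signs. Inequality (5) is dual to the bound for $M$ on $L^2(1/w)$.

Define the seminorms
$$[\varphi]_J=\|\Delta_JT\varphi\|_u.$$
If $\varphi=0$ on $J$, property (P) gives
$$T\varphi(x)-T\varphi(x')=(x'-x)\int h(x,t)h(x',t)\varphi(t)\,d\sigma(t),\qquad x,x'\in J.\tag{6}$$
Here $h(x,t)h(x',t)\ge0$ for $t\notin J$.

**Lemma 3.** *Suppose $\Psi$ is monotone on $J$ and $|\Phi(x)-\Phi(x')|\le|\Psi(x)-\Psi(x')|$ there. Then $\|\Delta_J\Phi\|_u\lesssim\|\Delta_J\Psi\|_u$. In particular, $[\varphi]_J\lesssim[\psi]_J$ if $|\varphi|\le\psi$ and $\psi=0$ on $J$.*

*Proof.* The children of $J$ are ordered on the line. So $|\langle\Phi\rangle_K-\langle\Phi\rangle_L|\le|\langle\Psi\rangle_K-\langle\Psi\rangle_L|$ for any two children $K,L$. Averaging over $L$ gives
$$|\Delta_J\Phi|\le|\Delta_J\Psi|+\langle|\Delta_J\Psi|\rangle_J1_J.$$
Apply (5). The last assertion follows from (6). ∎

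A *chain* is a subfamily of $\mathcal D$ totally ordered by inclusion.

**Lemma 4.** *For a chain $\gamma$, we have $\big\|\sum_{I\in\gamma}|\Delta_If|\big\|_U^2\lesssim\sum_{I\in\gamma}\|\Delta_If\|_U^2$.*

*Proof.* Let $I^\circ$ be the half of $I$ containing the next member of $\gamma$, and let $I^\circ=\emptyset$ for the last member. Choose $\epsilon_I=\pm1$ with $\epsilon_I\Delta_If\ge0$ on $I^\circ$. Then
$$|\Delta_If|\le\epsilon_I\Delta_If+2\cdot1_{I\setminus I^\circ}|\Delta_If|.$$
Sum over $I$. Use (4) for the first terms, and the disjointness of the sets $I\setminus I^\circ$ for the second. ∎

Call $(\varphi_K)_{K\in\mathcal D}$ an *exterior family* if $\varphi_K\ge0$ and $\varphi_K=0$ on $K$. For $\gamma\subset\mathcal D$, define
$$\mathcal E(\gamma)=\sum_{J\in\mathcal D}\Big[\sum_{K\in\gamma,\ K\supset J}\varphi_K\Big]_J^2.$$

**Lemma 5.** *For an exterior family and a chain $\gamma$, we have $\mathcal E(\gamma)\lesssim\big\|\sum_{K\in\gamma}\varphi_K\big\|_U^2$.*

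*Proof.* Let $P[E,F]$ be the positive operator with kernel $|h(x,t)|1_E(x)1_F(t)$. In this proof, "bounded" means of norm $\lesssim1$ from $L^2(U\sigma)$ to $L^2(u\omega)$. A term beyond the end of a finite sequence of intervals is the empty set.

*Step 1.* Let $L_1\supset L_2\supset\cdots$ belong to $\mathcal D$. Let $E_i$ be pairwise disjoint sets with $\operatorname{dist}(E_i,L_i)\ge|L_i|/2$. We claim that $\sum P[E_i,L_i]$ and $\sum P[L_i,E_i]$ are bounded.

For $x\in E_i$, put $k(x)=\min_{t\in L_i}|h(x,t)|$. By (P), $h(x,\cdot)$ has constant sign and modulus at most $3k(x)$ on $L_i$. For $j\ge i$ we thus have $k(x)\sigma(L_j)\le|T1_{L_j}(x)|$. By (3) and (2),
$$U^{-1}(L_j)\sum_{i\le j}\int_{E_i}k^2u\,d\omega\le\frac{U^{-1}(L_j)U(L_j)}{\sigma(L_j)^2}\le A.$$
By (T4), the operator $f\mapsto\sum_i1_{E_i}k\int_{L_i}f\,d\sigma$ is bounded. This proves the first claim. The second follows by symmetry.

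*Step 2.* Let $K,L$ be the two halves of an interval. Let $K^i\subset K$ and $L^i\subset L$ be the intervals of length $2^{-i}|K|$ that touch their common endpoint. Then
$$P[K,L]\le\sum_{i\ge0}P[K^i\setminus K^{i+1},L^i]+\sum_{i\ge0}P[K^i,L^i\setminus L^{i+1}].$$
So $P[K,L]$ is bounded by Step 1.

*Step 3.* Write $L'$ for the other half of $\hat L$. Let $P=\sum P[L,L']$, summed over all $L\ne I_0$ containing the smallest member of $\gamma$. Let $K_1\supset K_2\supset\cdots$ be the right halves among these $L$. Their contribution to $P$ is
$$\sum_iP[K_i\setminus K_{i+1},K_i']+\sum_iP[K_{i+1},K_i'].$$
The first sum is block diagonal, so it is bounded by Step 2. The second is bounded by Step 1, because $K_{i+1}'$ lies between $K_i'$ and $K_{i+1}$. Left halves are treated in the same way. Thus $P$ is bounded.

Suppose $x\in K\in\gamma$, $t\notin K$ and $h(x,t)\ne0$. Then $t\in L'$ for some $L\supset K$. Hence $1_K|T\varphi_K|\le P\varphi_K$.

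Finally, let $\Phi=\sum_{K\in\gamma}1_K(T\varphi_K-\langle T\varphi_K\rangle_K)$. Then $\mathcal E(\gamma)=\sum_J\|\Delta_J\Phi\|_u^2$. By (4) and (5),
$$\mathcal E(\gamma)^{1/2}\lesssim\Big\|\sum_{K\in\gamma}1_K|T\varphi_K|\Big\|_u\le\Big\|P\sum_{K\in\gamma}\varphi_K\Big\|_u\lesssim\Big\|\sum_{K\in\gamma}\varphi_K\Big\|_U.\qquad∎$$

### 3.3. From the tree to its paths

Of the two halves of an interval, call the one with larger $\omega$-mass *heavy* and the other *light*, breaking ties arbitrarily. A *heavy path* is a maximal sequence of intervals in which each is the heavy half of the preceding one. This is the heavy path decomposition familiar from Sleator and Tarjan's work on data structures.

Define *left paths* and *right paths* in the same way. Each of the three kinds of path partitions $\mathcal D$.

Let $v_J=\|\Delta_J\mathrm{id}\|_u^2$, where $\mathrm{id}(x)=x$.

**Lemma 6.** *For any numbers $a_W\ge0$, $W\in\mathcal D$,*
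$$\sum_Jv_J\Big(\sum_{W\supset J}a_W\Big)^2\lesssim\sum_{\gamma\text{ heavy}}\sum_Jv_J\Big(\sum_{W\in\gamma,\ W\supset J}a_W\Big)^2.\tag{7}$$

*Proof.* For $J\subset L$, let $n(L,J)$ be the number of light intervals $R$ with $J\subset R\subsetneq L$. We first show that
$$\sum_{J\subset L,\ n(L,J)=k}v_J\lesssim4^{-k}\sum_{J\subset L}v_J.\tag{8}$$
We may assume $k\ge2$. Every $J$ on the left lies in a light interval $R$ with $n(L,R)=k$. These intervals $R$ are pairwise disjoint.

Fix such an $R$. Let $R_1\supset\dots\supset R_k=R$ be the light intervals that contain $R$ and are strictly contained in $L$. The center of $\hat R_1$ is an endpoint of $R_1$, and $\hat R_2\subset R_1$. So the centers of $\hat R_1$ and $\hat R_2$ are at least $|R_2|\ge2^{k-2}|R|$ apart.

Given $x\in R$, we can therefore choose $i\in\{1,2\}$ with $|x-c_{\hat R_i}|\ge2^{k-3}|R|$. Every point of $\hat R_i\setminus R_i$ is at least this far from $x$. That set carries at least half of $\omega(\hat R_i)$, because $R_i$ is light. With $\phi=1_L(\mathrm{id}-\langle\mathrm{id}\rangle_L)$, we obtain
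$$2^{k-4}|R|\le\langle|x-\cdot|\rangle_{\hat R_i}\le|\phi(x)|+\langle|\phi|\rangle_{\hat R_i}\le2M\phi(x).$$
By (4),
$$\sum_{J\subset R}v_J\lesssim|R|^2u(R)\lesssim4^{-k}\int_R(M\phi)^2u\,d\omega.$$
Summing over $R$, and using (T3) and (4), proves (8).

Now let $b_k(J)$ be the sum of $a_W$ over $W\supset J$ with $n(W,J)=k$. If there are such $W$, they are exactly the members containing $J$ of a single heavy path $\gamma$. Let $\Sigma$ be the right side of (7). Then $\sum_Jv_Jb_0(J)^2\le\Sigma$.

For $k\ge1$, the interval $J$ lies in the light half $L$ of a member of $\gamma$, and $n(L,J)=k-1$. For fixed $\gamma$ these halves $L$ are disjoint. The quantity $\sum_{W\in\gamma,W\supset J}a_W$ is the same for all $J\subset L$. Thus (8) gives $\sum_Jv_Jb_k(J)^2\lesssim4^{-k}\Sigma$. Minkowski's inequality in $k$ proves (7). ∎

**Lemma 7.** *For every exterior family,*
$$\mathcal E(\mathcal D)\lesssim\sum_\gamma\mathcal E(\gamma),$$
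*where $\gamma$ runs over all left, right and heavy paths.*

*Proof.* Split each $\varphi_K$ into its parts to the left and to the right of $K$. By Lemma 3 and reflection, we may assume that $\varphi_K$ is supported in $\{t\le\inf K\}$.

In this proof $W$ always denotes a right half. Let $\lambda(J)$ be the left path containing $J$, and put
$$\psi_W=\sum_{K\in\lambda(\hat W),\ K\supset\hat W}\varphi_K,\qquad\theta_J=\sum_{K\in\lambda(J),\ K\supset J}\varphi_K.$$
Grouping the intervals $K\supset J$ by their left paths gives
$$\sum_{K\supset J}\varphi_K=\theta_J+\sum_{W\supset J}\psi_W,$$
and also
$$\sum_J[\theta_J]_J^2+\sum_W\sum_{J\subset W}[\psi_W]_J^2=\sum_{\lambda\text{ left}}\mathcal E(\lambda).\tag{9}$$
It remains to estimate $\sum_J[\sum_{W\supset J}\psi_W]_J^2$.

The support of $\psi_W$ lies to the left of $\hat W$, hence at distance at least $|W|$ from $W$. Put $a_W=\int h(c_W,t)^2\psi_W(t)\,d\sigma(t)$. By (6),
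$$T\psi_W(x)-T\psi_W(x')\asymp a_W(x'-x)\qquad\text{for }x<x'\text{ in }W.$$
Lemma 3, used in both directions, shows that for any collection $\mathcal W$ of right halves containing $J$,
$$\Big[\sum_{W\in\mathcal W}\psi_W\Big]_J^2\asymp v_J\Big(\sum_{W\in\mathcal W}a_W\Big)^2.$$
Lemma 6 therefore yields
$$\sum_J\Big[\sum_{W\supset J}\psi_W\Big]_J^2\lesssim\sum_{\gamma\text{ heavy}}\sum_J\Big[\sum_{W\in\gamma,\ W\supset J}\psi_W\Big]_J^2.$$

Let $W_1\supset W_2\supset\cdots$ be the right halves in a heavy path $\gamma$. The terms $\psi_{W_1}$, taken over all $\gamma$, are controlled by (9).

For $i\ge2$, the left path $\lambda(\hat W_i)$ begins at $W_{i-1}$. Hence $\psi_{W_i}=\sum_{W_i\subsetneq K\subset W_{i-1}}\varphi_K$, and all these $K$ belong to $\gamma$. It follows that
$$\sum_{i\ge2,\ W_i\supset J}\psi_{W_i}\le\sum_{K\in\gamma,\ K\supset J}\varphi_K.$$
By Lemma 3, these terms contribute $\lesssim\mathcal E(\gamma)$. ∎

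Each interval lies on exactly one path of each kind. So we will use Lemma 7 in the following form:
$$\text{if }\ \mathcal E(\gamma)\lesssim\sum_{K\in\gamma}e_K\ \text{ for every path }\gamma,\ \text{ then }\ \mathcal E(\mathcal D)\lesssim\sum_{K\in\mathcal D}e_K.\tag{10}$$

### 3.4. Proof of Proposition 2

We must bound $\mathsf B(f,g)=\int Tf\cdot g\,d\omega$ by $C\|f\|_U\|g\|_{1/u}$. By (3) for $I_0$, we may assume that $f$ and $g$ have mean zero. Then
$$\mathsf B(f,g)=\sum_{I,J}\mathsf B(\Delta_If,\Delta_Jg).$$
Replace the shorter of $I,J$ by its ancestor with the length of the longer. Call the pair *near* if the resulting intervals are equal or adjacent, and *far* otherwise.

**Far pairs.** A pair is far exactly when $I\subset L$ and $J\subset K$, where $L,K$ are nonadjacent intervals of equal length with adjacent parents. The pair $(L,K)$ is then unique. Each interval has at most three such partners.

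On $K$ we have $|T1_L|\ge\sigma(L)/(4|L|)$. So (2) and (3) give $U^{-1}(L)u(K)\lesssim|L|^2$. Cancellation in both variables gives
$$|\mathsf B(\Delta_If,\Delta_Jg)|\lesssim\frac{|I||J|}{|L|^3}\|\Delta_If\|_{L^1(\sigma)}\|\Delta_Jg\|_{L^1(\omega)}.$$
By Cauchy–Schwarz, the sum over $I\subset L$ and $J\subset K$ with $|I|=2^{-i}|L|$ and $|J|=2^{-j}|K|$ is
$$\lesssim2^{-i-j}\Big(\sum_I\|\Delta_If\|_U^2\Big)^{1/2}\Big(\sum_J\|\Delta_Jg\|_{1/u}^2\Big)^{1/2}.$$
Sum over $(L,K)$ using Cauchy–Schwarz and (4), and then sum over $i,j$.

**Near pairs of equal length.** It suffices to show $\|T\Delta_If\|_u\lesssim\|\Delta_If\|_U$. This follows from testing on the three children of $I$. The two halves are covered by (3). For the center, (P) gives
$$|T1_{\{c_I\}}|\le2\langle1_{\{c_I\}}\rangle_I\,|T1_I|.$$
So (3) and (5) imply $\|T1_{\{c_I\}}\|_u\lesssim\|1_{\{c_I\}}\|_U$.

**Near pairs of different lengths.** By symmetry, consider $|J|<|I|$. Let $f^J$ be the sum of $\Delta_If$ over all such $I$. By (4) applied to $g$, it suffices to prove
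$$\sum_J[f^J]_J^2\lesssim\|f\|_U^2.\tag{11}$$
Let $K^\pm=K\pm|K|$, with $\Delta_{K^\pm}=0$ if $K^\pm\notin\mathcal D$. Put $d_K=\langle f\rangle_K-\langle f\rangle_{\hat K}$. Then
$$f^J=\sum_{K\supsetneq J}(\Delta_{K^-}f+\Delta_{K^+}f)+\sum_{J\subset K\subsetneq I_0}1_{\hat K\setminus K}\Delta_{\hat K}f+\phi_J,\qquad\phi_J=\sum_{J\subset K\subsetneq I_0}d_K1_K.$$
We estimate the terms separately. Lemma 3 lets us replace a function vanishing on $J$ by any majorant vanishing on $J$.

*Neighbors.* Take $\varphi_K=|\Delta_{K^-}f|$ and follow a path $\gamma$ downward. When it passes from $K$ to its left half, the new left neighbor lies in $K^-$. When it passes to the right half, all later left neighbors lie in $K$, so they are disjoint from all earlier ones.

The intervals $K^-$, $K\in\gamma$, therefore form chains with disjoint supports. Lemmas 5 and 4 give $\mathcal E(\gamma)\lesssim\sum_{K\in\gamma}\|\Delta_{K^-}f\|_U^2$. Now apply (10) and (4). The terms with $K^+$ are symmetric.

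*Siblings.* Take $\varphi_K=1_{\hat K\setminus K}|\Delta_{\hat K}f|$. Along a path these functions have disjoint supports. Lemma 5 gives $\mathcal E(\gamma)\lesssim\sum_{K\in\gamma}\|\Delta_{\hat K}f\|_U^2$, and (10) applies again.

*Stopping intervals.* To treat $\phi_J$, construct a family $\mathcal F$ starting from $I_0$. For $F\in\mathcal F$, put $\alpha_F=\langle|f|\rangle_F$. Its successors are the maximal intervals $K\subsetneq F$ such that
$$\langle|f|\rangle_K>4\alpha_F\qquad\text{or}\qquad\|1_KT1_F\|_u^2>16A\,U(K).$$
Successors of the first kind have total $\sigma$-mass at most $\sigma(F)/4$. The union $E$ of those of the second kind has $U(E)\le U(F)/(16A)$. Hence
$$\sigma(E)^2\le U(E)U^{-1}(F)\le\sigma(F)^2/16.$$
The part $E_F$ of $F$ outside its successors thus has $\sigma(E_F)\ge\sigma(F)/2$. The same Cauchy–Schwarz inequality gives $U(E_F)\ge U(F)/(4A)$. The sets $E_F$ are disjoint, so
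$$\sum_{F\in\mathcal F}\alpha_F^2U(F)\lesssim\|Mf\|_U^2\lesssim\|f\|_U^2.\tag{12}$$

Let $\mathcal C_F$ consist of the intervals whose smallest containing member of $\mathcal F$ is $F$. For $K\in\mathcal C_F$, the stopping rule, (3) and (4) give
$$|\langle f\rangle_K|\le4\alpha_F,\qquad\sum_{J\subset K}[1_{F\setminus K}]_J^2\lesssim\|1_K(T1_F-T1_K)\|_u^2\lesssim U(K).\tag{13}$$

The function $\phi_J$ equals $\langle f\rangle_J$ on $J$. It equals $\langle f\rangle_{\hat K}$ on $\hat K\setminus K$ for $J\subset K\subsetneq I_0$. So for $J\in\mathcal C_F$,
$$\phi_J=\langle f\rangle_J1_F-\sum_{J\subset K\subsetneq F}d_K1_{F\setminus K}+1_{X\setminus F}\,\phi_F.\tag{14}$$

*First term of (14).* By (13), (4) and (3),
$$\sum_{J\in\mathcal C_F}\langle f\rangle_J^2[1_F]_J^2\lesssim\alpha_F^2U(F).$$
Sum over $F$ using (12).

*Second term of (14).* Fix $F$. Take $\varphi_K=|d_K|1_{F\setminus K}$ for $K\in\mathcal C_F\setminus\{F\}$, and $\varphi_K=0$ otherwise. For a path $\gamma$, write $\gamma_F=\gamma\cap(\mathcal C_F\setminus\{F\})$.

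If $J\subset K\subset L$, Lemma 3 gives $[1_{F\setminus L}]_J\lesssim[1_{F\setminus K}]_J$. Expanding the square, and using (13) and Lemma 4, we get
$$
\begin{aligned}
\mathcal E(\gamma)&\lesssim\sum_{\substack{K,L\in\gamma_F\\K\subset L}}|d_K||d_L|\sum_{J\subset K}[1_{F\setminus K}]_J^2\lesssim\sum_{\substack{K,L\in\gamma_F\\K\subset L}}|d_K||d_L|U(K)\\
&\le\Big\|\sum_{K\in\gamma_F}|d_K|1_K\Big\|_U^2\lesssim\sum_{K\in\gamma_F}\|\Delta_{\hat K}f\|_U^2.
\end{aligned}
$$
Apply (10), sum over $F$, and use (4).

*Third term of (14).* For $G\in\mathcal F\setminus\{I_0\}$, let $G^\uparrow$ be its predecessor in $\mathcal F$, and take $\varphi_G=\alpha_{G^\uparrow}1_{G^\uparrow\setminus G}$. Set all other $\varphi_K$ to zero. By (13), $1_{X\setminus F}|\phi_F|\le4\sum_{G\supset J}\varphi_G$ for $J\in\mathcal C_F$. So it suffices to bound $\mathcal E(\mathcal D)$.

Let $G_1\supset G_2\supset\cdots$ be the stopping intervals on a path $\gamma$. A path skips no generations, so $G_{i+1}^\uparrow=G_i$. Use (4) for $\varphi_{G_1}$, and Lemma 5 for the disjointly supported functions $\varphi_{G_2},\varphi_{G_3},\dots$. This gives
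$$\mathcal E(\gamma)\lesssim\|1_{G_1}T\varphi_{G_1}\|_u^2+\sum_i\alpha_{G_i}^2U(G_i).$$
The successors of any $F$ are disjoint, so (3) gives
$$\sum_{G^\uparrow=F}\|1_GT\varphi_G\|_u^2\le2\alpha_F^2\Big(\|T1_F\|_u^2+\sum_{G^\uparrow=F}U(G)\Big)\le4\alpha_F^2U(F).$$
Now (10) and (12) show that $\mathcal E(\mathcal D)\lesssim\|f\|_U^2$.

This proves (11), Proposition 2 and Theorem C. ∎

### 3.5. Transference

**Corollary 8.** *Let $T_k$ have kernel $k$ on a space $Q_0$ with finite measures $\sigma,\omega$, and let $\pi:Q_0\to X$ be measurable. Suppose that (1) holds with constant $N$ for the sets $\pi^{-1}(I)$, $I\in\mathcal D$. Suppose also that the operator with kernel $k(x,t)-h(\pi x,\pi t)$ has norm $\lesssim N$ from $L^p(\sigma)$ to $L^p(\omega)$. Then $\|T_k\|\lesssim N$.*

*Proof.* By (T1), the kernel $h(\pi x,\pi t)$ satisfies (1) on these sets with constant $\lesssim N$. This is the hypothesis of Theorem C for the image measures on $X$. The operator with this kernel is the composition of a conditional expectation, the tree operator and an isometry. ∎

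## 4. Proof of Theorem B

**Global testing.** Necessity is (T1). For sufficiency, let $L,K\in\mathcal I$ be disjoint, with $|L|=|K|\ge\operatorname{dist}(L,K)$. Testing on $L$ and letting $\varepsilon\to0$ gives
$$\sigma(L)^{1/p'}\omega(K)^{1/p}\le3\mathfrak T|L|.\tag{15}$$

Fix $\varepsilon$. Take $Q_0=[-2^n\varepsilon,2^n\varepsilon)$, with the tree whose minimal intervals have length $\varepsilon$. Let $\pi$ send each $[j\varepsilon,(j+1)\varepsilon)$ to its center.

If $x,t$ lie in the same minimal interval, the kernel of $H_\varepsilon$ and $h(\pi x,\pi t)$ both vanish. If they lie in the $j$th and $l$th intervals with $j\ne l$, the two kernels differ by $O(\varepsilon^{-1}|j-l|^{-2})$. The difference is therefore dominated by a constant times
$$\sum_{m\ge0}2^{-m}\sum_{L,K}|L|^{-1}1_K(x)1_L(t).$$
The inner sum runs over distinct dyadic intervals $L,K$ of length $2^m\varepsilon$ at distance at most $2^m\varepsilon$.

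By (15) and Hölder's inequality, each inner sum defines an operator of norm $\lesssim\mathfrak T$. Corollary 8 applies. Letting $n\to\infty$ gives $\|H_\varepsilon\|\lesssim\mathfrak T$.

**Local testing.** Clearly $\mathfrak T^{\rm loc}\le\mathfrak T$. If $f\ge0$ is supported on one side of $I$, then $A_If\le2\cdot1_I\lim_{\varepsilon\to0}|H_\varepsilon f|$. So (T1), monotone convergence and symmetry give $\mathcal A\lesssim\sup_\varepsilon\|H_\varepsilon\|$.

Conversely, let $Z_c$ have kernel $|x-t|^{-1}$ when $t<c\le x$ or $x<c\le t$, and zero otherwise. For $I=[a,b)$,
$$1_{\mathbb R\setminus I}|H_\varepsilon1_I|\le Z_a1_I+Z_b1_I,$$
and likewise for the adjoints. It thus suffices to show that $\{Z_c\}$ has $\ell^2$-bound $\lesssim\mathcal A$.

By duality, assume $p\ge2$. For $p>2$, take any $u\ge0$ with $\|u\|_{(p/2)'}=1$, and apply Lemma 1 to $\{A_I\}\cup\{(A_I')^*\}$. Enlarge $U$ so that $U>0$ and $\|U\|_{(p/2)'}\le2$. For $p=2$, take $u=U=1$. The weighted bounds for these rank-one operators say that
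$$u(I)\int_{\mathbb R\setminus I}\frac{U^{-1}d\sigma}{|t-c_I|^2}+U^{-1}(I)\int_{\mathbb R\setminus I}\frac{u\,d\omega}{|x-c_I|^2}\lesssim\mathcal A^2.\tag{16}$$

For $t<c\le x$, put $\xi=x-c$ and $\tau=c-t$. Then
$$|x-t|^{-1}\le\xi^{-1}1_{\{\tau\le\xi\}}+\tau^{-1}1_{\{\xi\le\tau\}}.$$
These are the kernels of a Hardy operator and an adjoint Hardy operator. Their conditions in (T4) follow from (16), with $I=[c-r,c)$ and $I=[c,c+2r)$ respectively. The case $x<c\le t$ is the same.

Thus $\|Z_cf\|_u\lesssim\mathcal A\|f\|_U$ for all $c$. Square, sum over a sequence $(c_i,f_i)$, apply Hölder's inequality, and take the supremum over $u$. This gives the required $\ell^2$-bound. ∎

## 5. The Cauchy transform

Write $z=x+iy$ and $w=t+is$ for points of the closed upper half-plane. For any interval $I$, let $Q_I=I\times[0,|I|)$.

**Proposition 9.** *Let $\sigma,\omega$ be finite measures on the closed upper half-plane. Let $I_0\in\mathcal I$ and $0<\eta\le|I_0|$. Suppose that the kernel $k(z,w)=(z-\bar w+i\eta)^{-1}$ satisfies (1) with constant $N$ for the boxes $Q_I$ with $I\subset100I_0$. Then its restriction to $Q_{I_0}\times Q_{I_0}$ has norm $\lesssim N$ from $L^p(\sigma)$ to $L^p(\omega)$.*

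*Proof.* Put $d=|x-t|+y+s+\eta\asymp|k|^{-1}$ and
$$\Pi(z,w)=\frac{y+s+\eta}{d^2}\asymp-\operatorname{Im}k(z,w).$$

*Step 1: comparison with the tree.* Use the tree of dyadic subintervals of $I_0$ of length at least $\eta$, taken half-open when forming boxes. Let $I(z)$ be the smallest of these intervals with $z\in Q_{I(z)}$, and let $\pi z=c_{I(z)}$. Then $\pi^{-1}(I)=Q_I$ and $|I(z)|\asymp y+\eta$.

If $I(z)$ and $I(w)$ are nested, then $h(\pi z,\pi w)=0$ and $d\asymp y+s+\eta$. If they are disjoint, then
$$|(z-\bar w+i\eta)-(\pi z-\pi w)|\lesssim y+s+\eta\lesssim|\pi z-\pi w|,$$
and so $d\lesssim|\pi z-\pi w|$. In both cases
$$|k(z,w)-h(\pi z,\pi w)|\lesssim\Pi(z,w).$$

By Corollary 8, it remains to bound the operator with kernel $\Pi$ on $Q_{I_0}\times Q_{I_0}$. Since $\overline{k(z,w)}=-k(w,z)$, duality reduces this to the kernel $Y/d^2$, where $Y=y+\eta$.

*Step 2: a Muckenhoupt condition.* If $|I|\ge\eta$ and $3\bar I\subset100I_0$, then
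$$\sigma(Q_I)^{1/p'}\omega(Q_I)^{1/p}\lesssim N|I|.\tag{17}$$
To see this, let $x_0$ be a median of the horizontal projection of $\sigma|_{Q_I}$. By reflection, assume that at least half of $\omega(Q_I)$ lies in $\{x\ge x_0\}$. Put $L=[x_0-|I|,x_0]$, so that $\sigma(Q_L)\ge\sigma(Q_I)/2$.

For $w\in Q_L$ and $z\in Q_I\cap\{x\ge x_0\}$, the number $z-\bar w+i\eta$ lies in the first quadrant and has modulus $\lesssim|I|$. Hence $|T_k1_{Q_L}(z)|\gtrsim\sigma(Q_L)/|I|$. Testing on $Q_L$ gives (17).

*Step 3: the positive operator.* By the one-third trick, there are two dyadic grids such that every interval of length $d$ lies in an interval of length at most $6d$ from one of them. For either grid, let $\mathcal G$ consist of its intervals that meet $I_0$ and satisfy $\eta\le|I|\le24|I_0|$. Then (17) holds on $\mathcal G$. The kernel
$$\sum_{I\in\mathcal G}|I|^{-2}1_{Q_I}(z)1_{Q_I}(w)$$
is $\lesssim d^{-2}$ everywhere. The sum of these kernels over the two grids is $\gtrsim d^{-2}$ on $Q_{I_0}\times Q_{I_0}$.

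So it suffices to verify (T5) with $m=Y^p\omega$. Its first condition follows from testing, because $Y/d^2\lesssim-\operatorname{Im}k$.

For the second, fix $L\in\mathcal G$ and put $q=p'$. For each integer $l\ge0$, define
$$\lambda_I=|I|^{-2}\,m\big(Q_I\cap\{2^{-l}|I|<Y\le2^{1-l}|I|\}\big),\qquad I\in\mathcal G,\ I\subset L.$$
Summing over $l$ gives $|I|^{-2}m(Q_I)$. For fixed $l$, the sets in this definition are disjoint, so $\sum_I\lambda_I|I|^2\le m(Q_L)$. Also, (17) gives
$$\lambda_I^{q-1}\sigma(Q_I)\lesssim\beta|I|^2,\qquad\beta=2^{-lq}N^q.$$
Consequently, for $j\ge0$,
$$\int\Big(\sum_{J\subset I,\ |J|=2^{-j}|I|}\lambda_J1_{Q_J}\Big)^{q-1}d\sigma\lesssim2^{-j}\beta|I|^2.$$
Summing over $j$ in the norm or quasinorm of $L^{q-1}$ gives $\int(\sum_{J\subset I}\lambda_J1_{Q_J})^{q-1}d\sigma\lesssim\beta|I|^2$.

The elementary inequality $(\sum_ia_i)^q\le q\sum_ia_i(\sum_{j\ge i}a_j)^{q-1}$ now yields
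$$\int\Big(\sum_I\lambda_I1_{Q_I}\Big)^qd\sigma\lesssim\beta\sum_I\lambda_I|I|^2\le2^{-lq}N^qm(Q_L).$$
Take $q$th roots and sum over $l$. This is the second condition of (T5). ∎

**Corollary 10.** *For all finite positive measures $\sigma,\mu$ on $\overline{\mathbb D}$ and all $0<\rho<1$,*
$$\|C_\rho\|_{L^p(\sigma)\to L^p(\mu)}\asymp\mathfrak T_p(C_\rho;\mathcal S),$$
*with constants depending only on $p$.*

*Proof.* Let $N$ be the right side. By (T1), only the upper bound needs proof. The kernel has real part at least $1/2$, so testing on the disc gives $\sigma(\overline{\mathbb D})^{1/p'}\mu(\overline{\mathbb D})^{1/p}\le2N$. Hence every kernel of size $O(1)$ has norm $\lesssim N$.

Write $\rho=e^{-\eta}$. We may assume $\eta\le1/100$, since otherwise the kernel is $O(1)$. Partition the circle into $2000$ equal arcs $E$, and let $I_E$ be the concentric arcs of length $1/100$. The kernel is $O(1)$ outside the disjoint sets $\{z\in S(I_E),\ w\in S(E)\}$.

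On $S(100I_E)$, use the coordinates $z=e^{i\zeta}$ and $w=e^{i\xi}$. The boxes $S(I)$ become the boxes $Q_I$, and
$$\frac1{1-\rho\bar wz}=\frac i{\zeta-\bar\xi+i\eta}+O(1).$$
Apply Proposition 9 to the restrictions of the measures to $S(100I_E)$, and sum over $E$. ∎

## 6. Proof of Theorem A

Let $\sigma=\sigma_\Theta$. It is carried by $\{\delta\le|\Theta|\le1/2\}$. Put
$$Cg(z)=\int\frac{g(w)\,d\sigma(w)}{1-\bar wz},\qquad z\in\mathbb D,$$
so that $C_\rho g(z)=Cg(\rho z)$. By Carleson's embedding theorem and duality, $C:L^q(\sigma)\to H^q$ is bounded for $1<q<\infty$.

By Corollary 10, it suffices to prove Theorem A with $\sup_\rho\|C_\rho\|$ in place of the testing constants. We need two identities.

**Every $f\in K^p_\Theta$ is a Cauchy integral.** This is a smooth form of the classical representation over a Carleson contour. The function $\tilde f(\zeta)=\Theta(\zeta)\overline{\zeta f(\zeta)}$ belongs to $H^p$ and has the same norm as $f$. The function $\chi/\Theta$ is smooth and bounded, with radial limits $\bar\Theta$ almost everywhere.

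Cauchy's formula, followed by Stokes' formula on discs of radius tending to $1$, gives
$$\overline{f(z)}=\frac1{2\pi i}\int_{\mathbb T}\frac{\tilde f(\zeta)\overline{\Theta(\zeta)}}{1-\zeta\bar z}\,d\zeta=\frac1\pi\int_{\mathbb D}\frac{\tilde f(w)\,\bar\partial\chi(w)}{\Theta(w)(1-w\bar z)}\,dA(w).$$
Thus
$$f=CDf,\qquad|Df|\le|\tilde f|/(\pi\delta)\quad\sigma\text{-a.e.},\tag{18}$$
where $D:K^p_\Theta\to L^p(\sigma)$ is linear and bounded.

**Every Cauchy integral expands in model space functions.** Define
$$Vg(z)=\int\frac{1-\overline{\Theta(w)}\Theta(z)}{1-\bar wz}\,g(w)\,d\sigma(w)=Cg(z)-\Theta(z)C(\bar\Theta g)(z).$$
This operator is bounded from $L^q(\sigma)$ to $H^q$ for $1<q<\infty$. For compactly supported $g$, the function $Vg$ is an integral of reproducing kernels, so it lies in $K^q_\Theta$. By density the same holds for all $g$. Since $|\Theta|\le1/2$ $\sigma$-a.e., telescoping gives
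$$Cg=\sum_{j\ge0}\Theta^jV(\bar\Theta^jg)\quad\text{in }\mathbb D.\tag{19}$$

**Boundedness.** For continuous $f\in K^p_\Theta$, (18) gives
$$\|f\|_{L^p(\mu)}=\lim_{\rho\to1}\|C_\rho Df\|_{L^p(\mu)}\lesssim\sup_\rho\|C_\rho\|\,\|f\|_p.$$

Conversely, suppose that $\mathcal J=\mathcal J_\mu$ is bounded. Put $\mathcal J_\rho f(z)=f(\rho z)$. We use a device of Aleksandrov [2]. The powers of the backward shift $S^*$ preserve $K^p_\Theta$, and they are uniformly bounded by M. Riesz's theorem. Comparing Taylor coefficients gives
$$\mathcal J_\rho=\mathcal J-(1-\rho)\sum_{n\ge1}\rho^{n-1}z^n\mathcal JS^{*n},\tag{20}$$
first on continuous functions and then by density. Hence $\|\mathcal J_\rho\|\lesssim\|\mathcal J\|$. By (19),
$$\|C_\rho\|\le\sum_{j\ge0}2^{-j}\|\mathcal J_\rho V\|\lesssim\|\mathcal J\|.$$
This proves part 1.

**Compactness.** Let $E_r$ be multiplication by $1_{\{|w|>r\}}$ on $L^p(\sigma)$, and put $\epsilon_r=\sup_\rho\|C_\rho E_r\|$. We must show that $\mathcal J$ is compact exactly when $\epsilon_r\to0$.

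The operator $C(1-E_r)D$ is compact from $K^p_\Theta$ to $C(\overline{\mathbb D})$. By (18), as an operator into $L^p(\mu)$ it differs from $\mathcal J$ by $O(\epsilon_r)$ in norm. So $\epsilon_r\to0$ implies compactness.

Conversely, let $\mathcal J$ be compact. By (19) and (20),
$$\epsilon_r\le4\sup_{n\ge0}\|\mathcal JS^{*n}VE_r\|.$$
Take $r_j\to1$, arbitrary integers $n_j\ge0$, and $g_j$ with $\|g_j\|_{L^p(\sigma)}\le1$. Fix $1<q<p$. Since $\sigma(\{|w|>r_j\})\to0$, Hölder's inequality gives $E_{r_j}g_j\to0$ in $L^q(\sigma)$.

The functions $S^{*n_j}VE_{r_j}g_j$ are therefore bounded in $K^p_\Theta$ and tend to zero in $H^q$. So they tend weakly to zero in $K^p_\Theta$, and their images under $\mathcal J$ tend to zero in norm. Hence $\epsilon_r\to0$. ∎

**Remark.** The proof uses only that $\sigma$ is a Carleson measure carried by $\{|\Theta|\le1/2\}$ and that $f=CDf$ with $D$ bounded. For an interpolating Blaschke product with zeros $z_n$, one has
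$$\overline{f(z)}=\sum_n\frac{\tilde f(z_n)}{\Theta'(z_n)(1-z_n\bar z)},$$
as one checks on the kernels at the zeros and extends by density. In that case Theorem A also holds with $\sum(1-|z_n|)\delta_{z_n}$ in place of $\sigma_\Theta$, with constants depending on the interpolation constant.

## References

1. A. B. Aleksandrov, *Invariant subspaces of shift operators. An axiomatic approach*, Zap. Nauchn. Sem. LOMI 113 (1981).
2. A. B. Aleksandrov, *On the existence of nontangential boundary values of pseudocontinuable functions*, Zap. Nauchn. Sem. POMI 222 (1995).
3. A. B. Aleksandrov, *On imbedding theorems for coinvariant subspaces of the shift operator. II*, Zap. Nauchn. Sem. POMI 262 (1999), 5–48.
4. M. Alexis, J. L. Luna-Garcia, E. Sawyer, I. Uriarte-Tuero, *The T1 theorem for the Hilbert transform fails when $p\ne2$*, arXiv:2301.10046.
5. A. D. Baranov, *Compact embeddings of model subspaces of the Hardy space*, arXiv:0712.0684; published version in Izv. Math. 73 (2009), 1077–1100.
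6. W. S. Cohn, *Carleson measures for functions orthogonal to invariant subspaces*, Pacific J. Math. 103 (1982).
7. J. B. Garnett, *Bounded Analytic Functions*, Springer, 2007.
8. T. Hytönen, *The two-weight inequality for the Hilbert transform with general measures*, arXiv:1312.0843.
9. T. Hytönen, E. Vuorinen, *A two-weight inequality between $L^p(\ell^2)$ and $L^p$*, arXiv:1608.07199.
10. M. Lacey, *Two-weight inequality for the Hilbert transform: a real variable characterization, II*, Duke Math. J. 163 (2014).
11. M. Lacey, E. Sawyer, C.-Y. Shen, I. Uriarte-Tuero, *Two-weight inequality for the Hilbert transform: a real variable characterization, I*, Duke Math. J. 163 (2014).
12. M. Lacey, E. Sawyer, C.-Y. Shen, I. Uriarte-Tuero, B. Wick, *Two weight inequalities for the Cauchy transform from $\mathbb R$ to $\mathbb C_+$*, arXiv:1310.4820.
13. M. Lacey, E. Sawyer, I. Uriarte-Tuero, *A two weight inequality for the Hilbert transform assuming an energy hypothesis*, arXiv:1001.4043.
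14. M. Lacey, E. Sawyer, I. Uriarte-Tuero, *Two weight inequalities for discrete positive operators*, arXiv:0911.3437.
15. B. Muckenhoupt, *Hardy's inequality with weights*, Studia Math. 44 (1972).
16. F. Nazarov, S. Treil, A. Volberg, *Two weight estimate for the Hilbert transform and corona decomposition for non-doubling measures*, arXiv:1003.1596.
17. F. Nazarov, A. Volberg, *The Bellman function, the two-weight Hilbert transform, and embeddings of the model spaces $K_\theta$*, J. Anal. Math. 87 (2002).
18. J. L. Rubio de Francia, *Factorization theory and $A_p$ weights*, Amer. J. Math. 106 (1984).
19. E. Sawyer, B. Wick, *The Hytönen–Vuorinen $L^p$ conjecture for the Hilbert transform, with an extended energy side condition, when $4/3<p<4$ and the measures share no point masses*, arXiv:2308.10733.
20. H. Tanaka, Y. Terasawa, *Positive operators and maximal operators in a filtered measure space*, J. Funct. Anal. 264 (2013).
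21. C. Thiele, S. Treil, A. Volberg, *Weighted martingale multipliers in the non-homogeneous setting and outer measure spaces*, Adv. Math. 285 (2015).
22. A. L. Volberg, S. R. Treil, *Imbedding theorems for invariant subspaces of backward shift operator*, Zap. Nauchn. Sem. LOMI 149 (1986), 38–51.
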